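# Cohomological dynamical degrees of rational maps without the standard conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Truong conjectured that the growth of the iterates of a dominant correspondence on ℓ-adic cohomology is governed by its numerical dynamical degrees. In positive characteristic this is known for endomorphisms, by work of Xie. For rational maps, even the finiteness of the growth rate was open. We prove the conjecture, over every algebraically closed field, for all dominant correspondences in dimension at most three, all birational maps of fourfolds and all pseudo-automorphisms of fivefolds. In arbitrary dimension we prove it in the four lowest and four highest cohomological degrees, and in every degree after passing to the graded pieces of a fixed filtration.

## 1. Introduction

Let $K$ be an algebraically closed field. Fix a prime $\ell\ne\operatorname{char}K$ and any embedding $\iota:\mathbb Q_\ell\to\mathbb C$. Put $H^i(Y)=H^i_{\text{ét}}(Y,\mathbb Q_\ell)\otimes_\iota\mathbb C$. We suppress Tate twists and write $\rho$ for the spectral radius.

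Let $Y,Z$ be smooth projective varieties of dimension $d$, with fixed ample classes $h_Y,h_Z$. A *correspondence* $c:Y\vdash Z$ is a $d$-cycle on $Y\times Z$ with rational coefficients. It induces $c^*:H^i(Z)\to H^i(Y)$. For effective $c$ put
$$\deg_k c=c\cdot h_Y^{d-k}h_Z^k,\qquad \delta_i(c)=\big(\deg_{\lfloor i/2\rfloor}c\cdot\deg_{\lceil i/2\rceil}c\big)^{1/2}.$$
An effective correspondence is *dominant* if each of its components dominates both factors. Dominant correspondences are composed generically, like rational maps. In general $(f^n)^*\ne(f^*)^n$.

Let $f$ be a dominant correspondence on a smooth projective variety $X$ of dimension $d$. By [T2, Theorem 1.1], the limit $\lambda_k(f)=\lim(\deg_kf^n)^{1/n}$ exists. It is the growth rate of $(f^n)^*$ on codimension $k$ cycles modulo numerical equivalence. Put
$$\chi_i(f)=\limsup_{n\to\infty}\big\|(f^n)^*|_{H^i(X)}\big\|^{1/n},\qquad \Lambda_i(f)=\lim_{n\to\infty}\delta_i(f^n)^{1/n}.$$
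Thus $\Lambda_{2k}=\lambda_k$ and $\Lambda_{2k+1}=\sqrt{\lambda_k\lambda_{k+1}}$. The *dynamical degree comparison conjecture* ([T1, Questions 2 and 4], [HT], [HTX]) asserts that
$$\chi_i(f)\le\Lambda_i(f).\tag{$\mathrm{DDC}_i$}$$
The number $\deg_kf^n$ is a matrix coefficient of $(f^n)^*$. So $(\mathrm{DDC}_{2k})$ implies that $\chi_{2k}(f)=\lambda_k(f)$ and that the limsup is a limit.

### Previous results

Write $D(X\times X)$ for the conjecture that homological and numerical equivalence agree on $d$-cycles of $X\times X$ with rational coefficients. Over $\mathbb C$, DDC is known by analytic methods [Di]. In positive characteristic the following was known.

- **Endomorphisms.** After Esnault–Srinivas [ES], Truong [T1, Theorem 1.1] proved $\max_i\chi_i=\max_k\lambda_k$; see also [Sh]. Hu [Hu] proved DDC for endomorphisms of abelian varieties, and Xie [X] proved it for all surjective endomorphisms. For finite correspondences, Xie proved that the two sequences have the same log-concave envelope.
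- **Assuming $D(X\times X)$.** Truong [T1, Theorem 1.1] proved $\max_i\chi_i=\max_k\lambda_k$ for dominant correspondences. Over $\overline{\mathbb F}_p$, Hu–Truong–Xie [HTX] proved equality of the log-concave envelopes, and hence DDC for rational maps.
- **Special varieties.** Hu–Truong [HT] deduced DDC from $D(X\times X)$ together with their Conjecture $G_r$. They obtained cases for abelian varieties and Kummer surfaces.

Without $D(X\times X)$, it was not known that $\chi_i(f)$ is finite; see [HTX, §1]. (The unconditional argument over $\overline{\mathbb F}_p$ in [T1, Theorem 1.2] bounds the spectral radii of the maps $(f^n)^*$. These do not control the norms when $(f^n)^*\neq(f^*)^n$.)

### New results

**Theorem A.** *Let $f$ be a dominant correspondence on a smooth projective variety $X$ of dimension $d$ over $K$. Then $(\mathrm{DDC}_i)$ holds in each of the following cases.*

1. *$i\le3$ or $i\ge2d-3$. In particular it holds for every $i$ if $d\le3$.*
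2. *$d=4$, $f$ is birational, and $i$ is arbitrary.*
3. *$f$ is birational and restricts to an isomorphism between two open sets whose complements have codimension at least $(d-1)/2$, and $i$ is arbitrary. This includes all pseudo-automorphisms of fivefolds.*

No conjecture on algebraic cycles and no resolution of singularities in higher dimension is assumed. For $d\le 3$, the theorem and the properties of $\lambda_k$ proved in [T2] answer all the questions of [T1, §1.1]. In every dimension it gives $\chi_2(f)=\lambda_1(f)$ and $\chi_{2d-2}(f)=\lambda_{d-1}(f)$.

The second theorem holds in all degrees and is uniform in the correspondence.

**Theorem B.** *For every $X$ and $i$, there are a finite filtration of $H^i(X)$, stable under all correspondences, and a constant $C$, such that every effective $c:X\vdash X$ satisfies*
$$\rho\big(c^*|_{H^i(X)}\big)\le\big\|c^*|_{\operatorname{gr}H^i(X)}\big\|\le C\,\delta_i(c).$$
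*If $D(X\times X)$ holds, the filtration is trivial.*

Hence $D(X\times X)$ alone implies the norm comparison conjecture of [HT], and DDC for all dominant correspondences. Unconditionally, $(\mathrm{DDC}_i)$ holds whenever $(f^n)^*=(f^*)^n$ on $H^i(X)$ for all $n$, since then $\chi_i(f)^n=\rho((f^n)^*)\le C\delta_i(f^n)$. This removes the log-concave envelopes from the results of [X] and [HTX].

We do not prove DDC for general $f$ when $4\le i\le2d-4$.

### Method

Section 2 proves a uniform trace estimate. It uses Xie's twisting by positive and negative powers of Frobenius [X], and Hu and Truong's use of log-concavity [HT].

Traces against algebraic cycles cannot detect numerically trivial classes, so a further idea is needed for Theorem A. In Section 3 we show that a "second difference" of the sequence $(f^n)^*$ factors through $H^{i-2}$ of varieties that do not depend on $n$. The support argument is in the spirit of Bloch–Srinivas [BS]. In Section 4 we control this second difference on $H^4$ of a fourfold, using a rigidity property of non-uniruled surfaces.

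## 2. A uniform trace estimate

A linear map between cohomology groups of smooth projective varieties is called *algebraic* if it is induced by a cycle with complex coefficients on the product. Composites and Poincaré adjoints of algebraic maps are algebraic.

We use the following standard bound ([T2, Lemma 2.2]; see also [FL]). If $w$ is a fixed cycle on a polarized smooth projective variety, then
$$|w\cdot c|\le C_w\deg c\tag{2.1}$$
for all effective cycles $c$ of complementary dimension.

**Proposition 2.1.** *Let $Y,Z$ be smooth projective of dimension $d$, and let $u:H^i(Y)\to H^i(Z)$ be algebraic. There is a constant $C$ such that $|\operatorname{Tr}(uc^*)|\le C\delta_i(c)$ for all effective $c:Y\vdash Z$.*

*Proof.* We first find $C$ such that, for all effective $c$ and all real $r>0$,
$$|\operatorname{Tr}(uc^*)|\le C\sum_{k=0}^dr^{k-i/2}\deg_kc.\tag{2.2}$$

*Step 1: $K=\overline{\mathbb F}_p$.* Finitely many cycles span the space of algebraic endomorphisms of $H^i(Z)$. Choose $\mathbb F_q$ over which these cycles, $Z$ and $h_Z$ are defined. Let $\mathrm{Fr}$ be the Frobenius endomorphism of $Z$, and put $F=\mathrm{Fr}^*$. Then $F$ commutes with every algebraic endomorphism of $H^i(Z)$. In particular it commutes with $uc^*$ for every $c$, whatever the field of definition of $c$.

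For $m\in\mathbb Z$ put
$$c_m=(1\times\mathrm{Fr}^m)_*c\quad(m\ge0),\qquad c_m=q^{md}(1\times\mathrm{Fr}^{-m})^*c\quad(m<0).$$
The morphism $\mathrm{Fr}$ is finite flat of degree $q^d$. Hence $c_m$ is effective, $c_m^*=c^*F^m$, and $\deg_kc_m=q^{mk}\deg_kc$.

Let $\mu$ be an eigenvalue of $F$ on $H^i(Z)$, and let $e_\mu$ be the projector of $H^*(Z)$ onto the generalized $\mu$-eigenspace. It is a polynomial in $F$, hence algebraic, as in [KM]. By Deligne's theorem [De], $|\mu|=q^{i/2}$ and $e_\mu$ vanishes outside degree $i$. The Lefschetz trace formula therefore gives a cycle $w_\mu$ with complex coefficients, independent of $c$ and $m$, such that
$$w_\mu\cdot c_m=\operatorname{Tr}(e_\mu uc^*F^m)=\mu^m\operatorname{Tr}(e_\mu uc^*).$$
The second equality holds because $e_\mu(F^m-\mu^m)$ is nilpotent and commutes with $uc^*$.

Apply (2.1) and sum over $\mu$. This gives (2.2) for $r=q^m$. Multiplying $C$ by $q^d$ gives it for all $r>0$.

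*Step 2: general $K$.* By linearity, assume that $u$ is induced by a subvariety $w$. Spread out $Y,Z,h_Y,h_Z,w$ over the spectrum $S$ of a finitely generated $\mathbb Z[1/\ell]$-subalgebra of $K$, so that $Y,Z$ are smooth, projective and polarized over $S$, and $w$ is flat. Fix a geometric point $s$ over a closed point of $S$.

Let $c\subset Y\times Z$ be any subvariety of dimension $d$. It defines a point of the relative Hilbert scheme. The closure of this point is proper and dominant over $S$, so it has a point above $s$. Thus $c$ specializes in a flat family to an effective cycle $c_s$ on $Y_s\times Z_s$.

Cycle classes of flat families are sections of the lisse cohomology sheaves. So specialization preserves the trace and the degrees in (2.2). The constant from Step 1 for $(Y_s,Z_s,w_s)$ therefore works for every $c$.

*Step 3: choice of $r$.* Let $c$ be irreducible and let $\varepsilon>0$. The numbers
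$$a_k=c\cdot(h_Y+\varepsilon h_Z)^{d-k}(h_Z+\varepsilon h_Y)^k\ \ge\ \deg_kc$$
are positive, and they are log-concave by the Khovanskii–Teissier inequalities. Take a supporting line at $i/2$ to the piecewise linear interpolation of $\log a_k$. It gives $r>0$ such that
$$r^{k-i/2}a_k\le(a_{\lfloor i/2\rfloor}a_{\lceil i/2\rceil})^{1/2}\quad\text{for all }k.$$
Insert this $r$ in (2.2) and let $\varepsilon\to0$. This proves the proposition for irreducible $c$. The general case follows, since Cauchy–Schwarz gives $\sum m_j\delta_i(c_j)\le\delta_i(\sum m_jc_j)$ for $m_j\geq 0$. ∎

**Proof of Theorem B.** Let $A\subset\operatorname{End}H^i(X)$ be the algebra of algebraic endomorphisms, and put
$$J=\{v\in A:\operatorname{Tr}(uv)=0\text{ for all }u\in A\}.$$
This is a two-sided ideal. All powers of an element of $J$ have trace zero, so $J$ consists of nilpotent elements and is a nilpotent ideal.

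Filter $H^i(X)$ by the subspaces $J^aH^i(X)$. The action of $A$ on the graded space factors through $A/J$. Finitely many functionals $\operatorname{Tr}(u\,\cdot)$ span the dual of $A/J$, so Proposition 2.1 gives the bound on the operator norm. Passing to the graded space does not change eigenvalues.

If $D(X\times X)$ holds, then $A$ is a quotient of the complexified algebra of numerical correspondences. That algebra is semisimple by Jannsen's theorem [Ja], so $J=0$. ∎

*Remark.* Suppose that the operator $G_r$, acting by $r^i$ on $H^i(X)$, is algebraic. This holds over $\overline{\mathbb F}_p$ by [KM]. For a fixed cycle $w$, the Lefschetz formula and Proposition 2.1 give
$$|w\cdot(G_r\circ c)|\le C\sum_ir^i\delta_i(c)\le2C\sum_kr^{2k}\deg_kc.$$
This is the inequality of Conjecture $G_r$ in [HT].

In low degrees, traces control norms.

**Corollary 2.2.** *Let $Y,Z$ be as above, and let $V,W$ be smooth, projective and equidimensional. Let $a:H^j(V)\to H^i(Z)$ and $b:H^i(Y)\to H^{j'}(W)$ be algebraic. Assume that either*

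*(a) $(2\dim V-j)+j'\le2$, or*

*(b) $j=j'\le1$.*

*Then there is a constant $C$ such that $\|bc^*a\|\le C\delta_i(c)$ for all effective $c:Y\vdash Z$.*

*Proof.* For algebraic $v':H^{j'}(W)\to H^j(V)$, Proposition 2.1 bounds $\operatorname{Tr}(v'bc^*a)=\operatorname{Tr}(av'b\,c^*)$. By finite-dimensionality, it suffices to show that every nonzero algebraic $v:H^j(V)\to H^{j'}(W)$ satisfies $\operatorname{Tr}(v'v)\ne0$ for some algebraic $v'$.

In case (a), $v$ is a Künneth component of a cycle class of codimension at most one on $V\times W$. Such a component is again a cycle class. In codimension at most one, homological and numerical equivalence agree (Matsusaka). So $v$ pairs nontrivially with some cycle of complementary dimension, and that cycle gives $v'$.

Case (b) reduces to (a). Indeed, for $j\le1$ the Lefschetz isomorphism $H^j(V)\to H^{2\dim V-j}(V)$ has an algebraic inverse ([Kl, Appendix to §2], [Sc, §4]). ∎

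## 3. The second difference

### 3.1 A criterion

Fix $i$. Write $M_n=(f^n)^*|_{H^i(X)}$ and
$$Q_{N,n}=M_{n+2N}-M_{n+N}M_N-M_NM_{n+N}+M_NM_nM_N.$$

**Lemma 3.1.** *If $\limsup_n\|Q_{N,n}\|^{1/n}\le\Lambda_i(f)$ for every $N\ge1$, then $(\mathrm{DDC}_i)$ holds.*

*Proof.* Fix $N$ and put $P_n=M_{n+N}-M_nM_N$. Then
$$P_{n+N}=M_NP_n+Q_{N,n},\qquad M_{n+N}=M_nM_N+P_n.$$
Let $\theta>\max\{\Lambda_i(f),\rho(M_N)^{1/N}\}$. Iterating the first recursion in each residue class modulo $N$ gives $\|P_n\|=O(\theta^n)$. The second then gives $\|M_n\|=O(\theta^n)$. By Theorem B,
$$\chi_i(f)\le\max\big\{\Lambda_i(f),\,(C\delta_i(f^N))^{1/N}\big\},$$
with $C$ independent of $N$. Let $N\to\infty$. ∎

### 3.2 Generic composition

We write $\diamond$ for the composition of dominant correspondences. For irreducible $c:Y\vdash Z$ and $e:Z\vdash W$, take the components of the scheme $c\times_Ze$ that dominate $Z$, with their multiplicities. Their push-forward to $Y\times W$ is $e\diamond c$. This operation is associative and bilinear, and it is reversed by transposition $c\mapsto c^t$.

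If $\phi$ is a generically finite surjective morphism, then $\phi\diamond c=(1\times\phi)_*c$. Consequently
$$(\phi\diamond c)^*=c^*\phi^*,\qquad(c\diamond\phi^t)^*=\phi_*c^*,\qquad\phi\diamond\phi^t=(\deg\phi)\,\mathrm{id}.\tag{3.1}$$

A *smooth alteration* is a generically finite surjection from a smooth projective variety. Every projective variety has one [dJ, Theorem 4.1].

Let $\pi:Z\to X$ and $\pi':Z'\to X$ be smooth alterations. For dominant $c:X\vdash X$, put
$$\tilde c=(\deg\pi\,\deg\pi')^{-1}\,\pi^t\diamond c\diamond\pi':Z'\vdash Z.$$
Then $(\pi'\times\pi)_*\tilde c=c$. We claim that, with $C$ independent of $c$,
$$\deg_k\tilde c\le C\deg_kc.\tag{3.2}$$
Since $\pi^*h_X$ and $\pi'^*h_X$ are big, there is $m$ such that $m\pi^*h_X-h_Z$ and $m\pi'^*h_X-h_{Z'}$ are effective. They remain effective on each component of $\tilde c$, because that component dominates both factors. In the product $\tilde c\cdot h_{Z'}^{d-k}h_Z^k$, replace the factors one at a time by the nef classes $m\pi'^*h_X$ and $m\pi^*h_X$. The product does not decrease, so (3.2) holds with $C=m^d$.

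**Lemma 3.2.** *Let $g:X\vdash X'$ be dominant, and let $\pi:Z\to X$ be a smooth alteration. Let $U\subset X$ be a dense open set over which every component of $g$ is finite and flat. Let $B\subset X'$ be the projection of $|g|\setminus(U\times X')$; it is closed, of dimension less than $d$. Then*
$$(g\diamond\pi)^*-\pi^*g^*=\epsilon^*$$
*for a $d$-cycle $\epsilon$ supported on $\pi^{-1}(X\setminus U)\times B$.*

*Proof.* The map $\pi^*g^*$ is induced by the refined pull-back $(\pi\times1)^!g\in CH_d(T)_{\mathbb Q}$, where $T=(\pi\times1)^{-1}|g|$.

Over $\pi^{-1}(U)$, every component of $T$ has dimension $d$ and dominates $Z$. Its multiplicity in the pull-back can therefore be computed over the generic point of $X$, where $\pi$ is flat. So the pull-back agrees with $g\diamond\pi$ on this open part of $T$.

By the localization sequence for Chow groups, their difference is represented by a cycle on the complement. That complement lies in $\pi^{-1}(X\setminus U)\times B$. ∎

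**Lemma 3.3.** *Let $\epsilon:Y\vdash Z$ be a correspondence, and let $B$ denote a closed subset of codimension at least $s$.*

*(a) If $\epsilon$ is supported on $B\times Z$, then $\epsilon^*|_{H^i(Z)}$ factors by algebraic maps through $H^{i-2s}(V)$.*

*(b) If $\epsilon$ is supported on $Y\times B$, then it factors by algebraic maps through $H^i(V)$.*

*In both cases $V$ is smooth projective of pure dimension $d-s$.*

*Proof.* Enlarge $B$ so that it has pure codimension $s$. Let $\nu:V\to B$ be a disjoint union of smooth alterations of its components. Proper surjections induce surjections on cycles with rational coefficients. In case (a) we can thus write $\epsilon=(\nu\times1)_*\epsilon_1$, and $\epsilon^*=\nu_*\epsilon_1^*$. In case (b) we can write $\epsilon=(1\times\nu)_*\epsilon_1$, and $\epsilon^*=\epsilon_1^*\nu^*$. ∎

### 3.3 Proof of Theorem A(1) and A(3)

Fix $N$ and put $g=f^N$. Choose a finite extension of $K(X)$ over which all points of the generic fibre of the first projection $|g|\to X$ become rational. Take a projective model on which these points define morphisms, and alter it. This gives a smooth alteration $\pi:Z\to X$ such that $\Phi=g\diamond\pi$ is a positive combination of generically finite *morphisms* $Z\to X$.

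Do the same for $g^t$. This gives $\pi':Z'\to X$ such that $\Phi'=\pi'^t\diamond g$ is a positive combination of transposes of such morphisms.

For dominant $c:X\vdash X$ we have $c=\pi\diamond\tilde c\diamond\pi'^t$. Associativity and (3.1) give
$$\begin{aligned}c^*&=\pi'_*\tilde c^*\pi^*,&(g\diamond c)^*&=\pi'_*\tilde c^*\Phi^*,\\(c\diamond g)^*&=\Phi'^*\tilde c^*\pi^*,&(g\diamond c\diamond g)^*&=\Phi'^*\tilde c^*\Phi^*.\end{aligned}$$
Taking $c=f^n$, we obtain the key identity
$$Q_{N,n}=E'\,\big(\widetilde{f^n}\big)^*E,\qquad E=\Phi^*-\pi^*g^*,\quad E'=\Phi'^*-g^*\pi'_*.\tag{3.3}$$
The maps $E$ and $E'$ do not depend on $n$. Apply Lemma 3.2 to $(g,\pi)$, and apply it to $(g^t,\pi')$ and transpose. It shows that $E$ and $E'$ are induced by cycles on $Z\times X$ and $X\times Z'$, each supported on a product of two proper closed subsets.

*Part (1).* Suppose $i\le3$. By Lemma 3.3(a), $E$ factors through some $H^{i-2}(V)$ and $E'$ through some $H^{i-2}(W)$. Since $i-2\le1$, Corollary 2.2(b) and (3.2) give
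$$\|Q_{N,n}\|\le C_N\,\delta_i(f^n)\quad\text{for all }n.\tag{3.4}$$
Lemma 3.1 now gives $(\mathrm{DDC}_i)$.

For $i\ge2d-3$, apply this to $f^t$. By Poincaré duality, $\chi_i(f)=\chi_{2d-i}(f^t)$, and clearly $\Lambda_i(f)=\Lambda_{2d-i}(f^t)$.

*Part (3).* Put $s=\lceil(d-1)/2\rceil$. The hypothesis passes to iterates, so $g$ restricts to an isomorphism $U\to U'$ between open sets whose complements have codimension at least $s$. Use these open sets in Lemma 3.2. The cycles inducing $E$ and $E'$ are then supported on $Z\times(X\setminus U')$ and $(X\setminus U)\times Z'$ respectively.

By Lemma 3.3, $E$ factors through $H^i(V)$ with $\dim V=d-s$, and $E'$ factors through $H^{i-2s}(W)$. We have
$$(2\dim V-i)+(i-2s)=2(d-2s)\le2.$$
So Corollary 2.2(a) gives (3.4) for every $i$, and Lemma 3.1 applies. ∎

## 4. Birational maps of fourfolds

Now let $d=4$ and let $f$ be birational. By Theorem A(1), only $i=4$ remains.

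We use an analogue of the Picard–Manin space of a surface; compare [BFJ], and [BBS] for complex fourfolds. Infinitely near non-uniruled surfaces will play the role of infinitely near points. The last step is modelled on the stabilization of Diller–Favre [DF] and on the commensurating actions of [CC].

### 4.1 The space $\mathcal H$

Let $L=K(X)$. A *model* is a normal projective variety whose function field is identified with $L$. Call a model $Y$ *good* if there are a finite smooth alteration $\tau:Z\to Y$ and a finite group $G\subset\operatorname{Aut}(Z/Y)$ such that $Z/G\to Y$ is a universal homeomorphism. Smooth models are good.

Every model $Y_0$ is dominated by a good one. Indeed, [dJ, Theorem 7.3] gives a $G$-invariant smooth alteration $Z\to Y_0$ with $K(Z)^G$ purely inseparable over $L$. Take for $Y$ the space $Z/G$ with structure sheaf $\mathcal O_{Z/G}\cap L$. In characteristic $p$, this is the normalization in $L$ of a Frobenius twist of $Z/G$.

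For good $Y$ we have $H^*(Y)=H^*(Z)^G$. So the intersection form identifies $H^4(Y)$ with the homology group $H_4(Y)=H^4(Y)^\vee$. Put
$$\mathcal H=\varinjlim_{Y\text{ good}}H^4(Y).$$
This space carries a nondegenerate symmetric form $(\ ,\ )$. Write $x_Y$ for the orthogonal projection of $x\in\mathcal H$ to $H^4(Y)$. The map $f$ acts on $L$, and hence on $\mathcal H$ by an isometry $\sigma$. For $\alpha\in H^4(X)$ we have $M_n\alpha=(\sigma^n\alpha)_X$.

Call $x\in H^4(Y)$ *algebraic* if it is a linear combination of classes of surfaces in $Y$. Averaging over $G$ shows that this holds if and only if $\tau^*x$ is a combination of cycle classes. Since any two smooth alterations are dominated by a third, $\tau$ may be replaced here by any smooth alteration of $Y$. So the algebraic classes form a subspace $\mathcal A\subset\mathcal H$, stable under $\sigma^{\pm1}$ and under all projections $x\mapsto x_Y$.

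### 4.2 Rigidity of non-uniruled surfaces

A surface is *uniruled* if it is rationally dominated, possibly inseparably, by the product of a curve and $\mathbb P^1$. The group $H^2$ of a smooth projective uniruled surface is spanned by divisor classes, as one sees by pushing forward from a ruled surface.

For local rings, $R'\succ R$ means that $R'$ dominates $R$. We identify a prime divisor with its valuation ring, and write $\kappa(R)$ for the residue field. We use two results of Abhyankar [Ab, Proposition 3 and Theorem 3].

- **(A1)** Let a divisorial valuation $v$ dominate a regular local ring of dimension at least two of a variety. The sequence of quadratic transforms along $v$ is finite and ends with the valuation ring of $v$. If $R$ is the penultimate term, then $v=\operatorname{ord}_R$, and its residue field is $\kappa(R)(t_1,\dots,t_{e-1})$ with $e=\dim R\ge2$.
- **(A2)** If a two-dimensional regular local ring dominates another with the same fraction field, it is an iterated quadratic transform of it.

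Let $\mathcal R$ be the set of two-dimensional regular local rings $R\subset L$ that occur on some model, and for which $\kappa(R)$ is the function field of a non-uniruled surface. Let $\mathcal B\subset\mathcal R$ consist of those that dominate a local ring of $X$. The map $f$ induces a permutation of $\mathcal R$, again written $\sigma$.

**Lemma 4.1.** *Let $R\in\mathcal R$. Let $Y$ be a model on which every valuation dominating $R$ is centred at a smooth point. If $R$ dominates no local ring of $Y$, then some prime divisor of $Y$ dominates $R$.*

*Proof.* Embed $Y$ in a projective space. Since $R$ is factorial, the map $\operatorname{Spec}R\dashrightarrow Y$ is given by elements $r_0,\dots,r_m\in R$ with no common factor. It is not a morphism, so all $r_j$ lie in the maximal ideal $\mathfrak m_R$.

Let $\Gamma\to\operatorname{Spec}R$ be the closure of its graph, and let $W\subset Y$ be the closure of the image of the closed fibre. That fibre has dimension at most one over $\kappa(R)$, so $\dim W\le3$.

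Let $Y_t$ be a general hyperplane section, corresponding to $r=\sum t_jr_j\in\mathfrak m_R$. It is smooth along the smooth locus of $Y$ and contains no component of $W$. The map $\operatorname{Spec}R\dashrightarrow Y$ is a local isomorphism at all but finitely many primes of height one. A general $r$ lies in none of these exceptional primes. So for a prime factor $\mathfrak p$ of $r$, the fraction field of $R/\mathfrak p$ is the function field of $Y_t$.

Localizing the normalization of $R/\mathfrak p$ gives a divisorial valuation $w$ of the threefold $Y_t$, with residue field finite over $\kappa(R)$. The composite of $\operatorname{ord}_{\mathfrak p}$ and $w$ dominates $R$. Hence the centre of $w$ lies in $W$ and is a smooth point of $Y_t$.

If this centre had codimension at least two in $Y_t$, the residue field of $w$ would be ruled by (A1). Then $\kappa(R)$ would be uniruled, which it is not. So $W\cap Y_t$ contains a surface, and $\dim W=3$.

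Thus some point of the closed fibre of $\Gamma$ maps to the generic point of a prime divisor $D\subset Y$. Its local ring dominates the valuation ring $\mathcal O_{Y,D}$, so it equals that ring. Hence $D\succ R$. ∎

**Lemma 4.2.**

*(a) Every $R\in\mathcal B$ is an iterated quadratic transform of a local ring of $X$.*

*(b) The elements of $\mathcal B$ dominated by a given valuation form a chain. The chain is finite for a divisorial valuation, and empty for a prime divisor of $X$.*

*(c) The sets $\mathcal B$ and $\sigma\mathcal B$ have finite symmetric difference.*

*Proof.* (a) Consider the quadratic sequence along $\operatorname{ord}_R$ that starts on $X$. Let $R_0$ be its last term dominated by $R$. Since $R$ is not a valuation ring, $e=\dim R_0\ge2$.

On a model containing $R_0$, blow up the closure of the corresponding point and normalize. The result is smooth along the fibre over that point, and $R$ dominates none of its local rings. By Lemma 4.1, one of its prime divisors dominates $R$. This divisor also dominates $R_0$, so it is $\operatorname{ord}_{R_0}$. Therefore
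$$\kappa(R_0)\subset\kappa(R)\subset\kappa(R_0)(t_1,\dots,t_{e-1}).$$
Since $\kappa(R)$ is not uniruled, it is algebraic over $\kappa(R_0)$. So $e=2$. By (A2) and the choice of $R_0$, we get $R=R_0$.

(b) By (a), these rings lie in the quadratic sequence along the valuation. Now apply (A1).

(c) We have $\sigma\mathcal B=\mathcal B(X')$, the set defined like $\mathcal B$ for the smooth model $X'$ obtained by transporting $X$ by $f$. If $R\in\mathcal B\setminus\mathcal B(X')$, Lemma 4.1 gives a prime divisor of $X'$ dominating $R$. By (b), it is one of the finitely many prime divisors of $X'$ that are not divisors of $X$. Each of these dominates only finitely many elements of $\mathcal B$. Exchanging $X$ and $X'$ completes the proof. ∎

### 4.3 Exceptional classes

For $R\in\mathcal R$, let $S_R$ be the unique minimal smooth projective surface with function field $\kappa(R)$. Let $T_R\subset H^2(S_R)$ be the orthogonal complement of the divisor classes. The intersection form on $T_R$ is nondegenerate, and the orthogonal projector onto $T_R$ is algebraic. Every $\beta\in T_R$ restricts to zero on every curve of $S_R$.

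Write $R=\mathcal O_{Y_0,\eta}$. After a blow-up away from $\eta$, we may assume that $\overline{\{\eta\}}\dashrightarrow S_R$ is a morphism. On a sufficiently high good model $Y$, the scheme-theoretic preimage of $\overline{\{\eta\}}$ is a Cartier divisor $\Theta$. It comes with a morphism $\psi:\Theta\to S_R$.

For $\beta\in T_R$, let $e_R\beta\in\mathcal H$ be the image of $\psi^*\beta\cup\operatorname{cl}(\Theta)\in H^4_\Theta(Y)$. This is compatible with pull-back to higher models, and
$$(e_R\beta,x)=\int_{[\Theta]}\psi^*\beta\cup x\qquad(x\in H^4(Y)).$$

A prime divisor $D\succ R$ of a good model $Y$ has a dominant rational map $\psi_D:D\dashrightarrow S_R$. Let $[D,\beta]\in H^4(Y)$ be the class representing the functional $x\mapsto\int_D\psi_D^*\beta\cup x$. The integral is taken on the closure of the graph of $\psi_D$.

We claim that on *every* good model $Y$,
$$(e_R\beta)_Y=\sum_{D\subset Y,\ D\succ R}\operatorname{ord}_D(\mathfrak m_R)\,[D,\beta].\tag{4.1}$$
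On a high model this holds because $\psi^*\beta$ vanishes on the components of $\Theta$ that do not dominate $S_R$. To descend to $Y$, consider a divisor whose image $W\subset Y$ has dimension at most two. The restriction to $W$ of any $x\in H^4(Y)$ is a multiple of the square of a hyperplane class. So this divisor contributes a multiple of the integral of $\psi^*\beta$ over a $1$-cycle, which is zero. This proves (4.1).

Formula (4.1) shows that $e_R$ is independent of all choices. Put $\mathcal T_R=e_RT_R$. Then $\sigma\mathcal T_R=\mathcal T_{\sigma R}$.

**Lemma 4.3.** *The spaces $\mathcal T_R$, for $R\in\mathcal B$, are orthogonal to $H^4(X)$, to $\mathcal A$ and to one another. Moreover $(e_R\beta,e_R\beta')=-(\beta,\beta')$.*

*Proof.* Orthogonality to $H^4(X)$ follows from (4.1) and Lemma 4.2(b). The pairing of $e_R\beta$ with a surface $W$ is the integral of $\psi^*\beta$ over the $1$-cycle $\Theta\cdot W$, so it vanishes.

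For $R,R'\in\mathcal B$, on a common high model $Y$ we have
$$(e_R\beta,e_{R'}\beta')=\int_{\Theta\cdot\Theta'}\psi^*\beta\cup\psi'^*\beta',\qquad\Theta\cdot\Theta'\in CH_2(|\Theta|\cap|\Theta'|).$$
Only surfaces dominating both $S_R$ and $S_{R'}$ contribute. If there is none, the pairing is zero. Otherwise some valuation dominates both rings, and by Lemma 4.2(b) we may assume $R'\succ R$. Let $\phi:S_{R'}\dashrightarrow S_R$ be the induced map.

Let $Y_{R'}$ be the base change of $Y$ to $\operatorname{Spec}R'$. Its closed fibre $\Theta'_0$ is a proper curve over $\kappa(R')$, and the contributing surfaces correspond to closed points $z$ of this curve. Such a point contributes $[\kappa(z):\kappa(R')]\,(\phi^*\beta,\beta')$. Hence
$$(e_R\beta,e_{R'}\beta')=\deg\big(\mathcal O(\Theta)|_{\Theta'_0}\big)\,(\phi^*\beta,\beta').$$
On $Y_{R'}$, the ideal of $\Theta$ is generated by $\mathfrak m_R$. If $R'\ne R$, then $\mathfrak m_RR'$ is principal by (A2), so the degree is $0$. If $R'=R$, the degree is $-1$, by the projection formula for the map from $Y_R$ to the blow-up of $\mathfrak m_R$. ∎

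Put $\mathcal T=\bigoplus_{R\in\mathcal B}\mathcal T_R$.

**Proposition 4.4.** *We have $H^4(X)^\perp\subset\mathcal T+\mathcal A$. Moreover,*
$$\mathcal A^\perp=\big(\mathcal A^\perp\cap H^4(X)\big)\oplus\mathcal T.\tag{4.2}$$

*Proof. Step 1.* Let $\mu:Y\to X$ be a good model, and let $a\in H^4(Y)$ satisfy $a_X=0$. We show that $a$ lies in
$$\mathcal S_Y=\mathcal A+\sum_{R\in\mathcal B}(\mathcal T_R)_Y.$$
Say that a class is *carried by* a subvariety $W\subset Y$ if it equals $\nu_*\gamma$, where $\nu:V\to W$ is a surjection from a smooth projective variety and $\gamma\in H_4(V)$. If $\dim W\le2$, such a class is algebraic.

Let $U\subset X$ be the largest open set over which $\mu$ is an isomorphism. Its complement has codimension at least two. The alteration $\pi=\mu\tau:Z\to X$ is finite and flat over $U$, and
$$\pi^t\diamond\pi=\frac{\deg\pi}{|G|}\sum_{g\in G}g.$$
Apply Lemma 3.2 to the correspondence $\pi^t$ and the alteration $\pi$. The class $\tau^*a$ is $G$-invariant and $\pi_*\tau^*a=0$. So $(\deg\pi)\tau^*a=\epsilon^*\tau^*a$, with $\epsilon$ supported on $\pi^{-1}(X\setminus U)\times Z$. Altering the components of $\epsilon$ and pushing forward by $\tau$, we see that $a$ is a sum of classes carried by subvarieties of $\mu^{-1}(X\setminus U)$.

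It remains to show that a class $\nu_*\gamma$ carried by a $\mu$-exceptional prime divisor $D$ lies in $\mathcal S_Y$. Let $R_D$ be the penultimate ring given by (A1), and put $e=\dim R_D$. There are finitely many such $D$. We argue by descending induction on $R_D$, ordered by domination.

The divisor $D$ is birational to $D_1=S\times\mathbb P^{e-1}$, where $S$ is a smooth projective model of $\kappa(R_D)$, of dimension at most two. Take $S=S_{R_D}$ if $R_D\in\mathcal B$. Let $D_2$ be the closure of the graph of $D\dashrightarrow D_1$. After altering $V$, we may assume that $\nu$ factors through $D_2$. Let $\gamma_2\in H_4(D_2)$ and $\gamma_1\in H_4(D_1)=H^2(D_1)$ be the images of $\gamma$.

Modulo divisor classes, $\gamma_1$ is the pull-back of a class $\beta\in H^2(S)$. We can take $\beta\in T_{R_D}$ if $R_D\in\mathcal B$. Otherwise $S$ is a point, a curve or a uniruled surface, and we can take $\beta=0$.

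The class $\gamma_2-\beta\cap[D_2]$ then vanishes in the Borel–Moore homology of a dense open subset of $D_2$. So it comes from a closed subset of dimension at most two, and is a combination of classes of surfaces. If $\beta=0$, we are done. Otherwise $\nu_*\gamma\equiv[D,\beta]$ modulo $\mathcal A$, and (4.1) gives
$$[D,\beta]=(e_{R_D}\beta)_Y-\sum_{D'\ne D,\ D'\succ R_D}\operatorname{ord}_{D'}(\mathfrak m_{R_D})\,[D',\beta].$$
Each $D'$ in this sum is exceptional, $R_{D'}$ strictly dominates $R_D$, and $[D',\beta]$ is carried by $D'$. The induction hypothesis completes Step 1.

*Step 2.* For a good model $Y\to X$, the set
$$\Sigma(Y)=\{R\in\mathcal B:(\mathcal T_R)_Y\ne0\}$$
is finite, by (4.1) and Lemma 4.2(b). Hence any $a\in H^4(X)^\perp$ is orthogonal to all but finitely many $\mathcal T_R$. By Lemma 4.3 we can write $a=t+a'$, with $t\in\mathcal T$ and $a'$ orthogonal to $\mathcal T$ and to $H^4(X)$.

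Choose a good $Y\to X$ with $a'\in H^4(Y)$. Then choose a good $Y'\to Y$ such that $\mathcal T_R\subset H^4(Y')$ for all $R\in\Sigma(Y)$. Step 1, applied on $Y'$, gives
$$a'=z+\sum_R(e_R\beta_R)_{Y'},\qquad z\in\mathcal A.$$
Pair this equation with $\mathcal T_R$ for $R\in\Sigma(Y)$. Since $\mathcal T_R\subset H^4(Y')$, Lemma 4.3 gives $\beta_R=0$ for these $R$. Projecting to $Y$ now gives $a'=z_Y\in\mathcal A$. This proves the first assertion. In particular $\mathcal H=H^4(X)+\mathcal T+\mathcal A$.

*Step 3.* Let $x\in\mathcal A^\perp$. Projection to $H^4(X)$ is self-adjoint and preserves $\mathcal A$, so $x_X\in\mathcal A^\perp$. Write $x-x_X=t+z$ with $t\in\mathcal T$ and $z\in\mathcal A$. Then $z=x-x_X-t$ is orthogonal to $\mathcal A$ and to $H^4(X)$. It is also orthogonal to $\mathcal T$, being algebraic. So $z=0$, and (4.2) follows. ∎

### 4.4 Growth of exceptional classes

**Proposition 4.5.** *For $a,b\in\mathcal T+\mathcal A$, we have $\limsup_n|(\sigma^na,b)|^{1/n}\le\lambda_2(f)$.*

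*Proof.* For a good model $\mu:Y\to X$, put $\pi=\mu\tau$ and $c_n=(\deg\pi)^{-1}\pi^t\diamond f^n\diamond\pi$. The cycle $(\tau\times\tau)_*c_n$ is $\deg\pi$ times the graph of $f^n$ on $Y$. Together with (3.2), this gives
$$(c_n^*\tau^*x,\tau^*y)=(\deg\pi)(\sigma^nx,y)\quad\text{for }x,y\in H^4(Y),\qquad\deg_2c_n\le C\deg_2f^n.\tag{4.3}$$

Since $\sigma\mathcal A=\mathcal A$ and $\mathcal A\perp\mathcal T$, it suffices to treat the cases $a,b\in\mathcal A$ and $a,b\in\mathcal T$.

*The case $a,b\in\mathcal A$.* Choose $Y$ with $a,b\in H^4(Y)$. The endomorphism $u(x)=(x,\tau^*b)\,\tau^*a$ of $H^4(Z)$ is algebraic, and $\operatorname{Tr}(uc_n^*)=(c_n^*\tau^*a,\tau^*b)$. Proposition 2.1 and (4.3) give the bound.

*The case $a,b\in\mathcal T$.* Choose a finite set $\Sigma_0\subset\mathcal B$ with $a,b\in\bigoplus_{R\in\Sigma_0}\mathcal T_R$, and put $\mathcal B_0=\mathcal B\setminus\Sigma_0$. Let $\mathcal B'$ be the set of $R\in\mathcal B_0$ whose whole forward orbit, or whole backward orbit, under $\sigma$ lies in $\mathcal B_0$. That half-orbit then lies in $\mathcal B'$.

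The rest of $\mathcal B_0$ is a disjoint union of finite strings $R,\sigma R,\dots,\sigma^mR$, each ending in $\mathcal B_0\setminus\sigma^{-1}\mathcal B_0$. The latter set is finite by Lemma 4.2(c). So $\Sigma=\mathcal B\setminus\mathcal B'$ is finite.

Let $P$ be the orthogonal projection of $\mathcal H$ onto the finite-dimensional space
$$\mathcal V=H^4(X)\oplus\bigoplus_{R\in\Sigma}\mathcal T_R.$$
Put $\mathcal V_0=\mathcal V\cap\mathcal A^\perp$; it contains $a$ and $b$. For $x\in\mathcal V_0$ we have $\sigma x\in\mathcal A^\perp$. So (4.2) gives
$$\sigma x=P\sigma x+\sum_{R\in\mathcal B'}t_R,\qquad P\sigma x\in\mathcal V_0,\quad t_R\in\mathcal T_R.$$
If $\sigma^{-1}R\in\mathcal B'$, then $x\perp\mathcal T_{\sigma^{-1}R}$, so $t_R=0$. Otherwise the forward orbit of $R$ lies in $\mathcal B'$, so $P\sigma^nt_R=0$ for all $n\ge0$. Hence $P\sigma^{n+1}x=P\sigma^n(P\sigma x)$. The endomorphism $\sigma_0=P\sigma|_{\mathcal V_0}$ therefore satisfies
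$$\sigma_0^n=P\sigma^n|_{\mathcal V_0},\qquad(\sigma^na,b)=(\sigma_0^na,b).$$
It remains to show that $\rho(\sigma_0)\le\lambda_2(f)$.

Choose $Y$ high enough to carry the divisors $\Theta$ for all $R\in\Sigma$. Each map $\tau^*e_R$ is induced by the cycle $\tau^*\Theta$, mapped to $Z\times S_R$. By Lemma 4.3, the orthogonal projector $\Pi$ of $H^4(Z)$ onto $\tau^*\mathcal V$ is a linear combination of $\pi^*\pi_*$ and the composites of the maps $\tau^*e_R$ with their adjoints. Since the projectors onto the $T_R$ are algebraic, $\Pi$ is algebraic.

By (4.3), $\Pi c_n^*\tau^*x=\tau^*P\sigma^nx$ for $x\in\mathcal V$. Theorem B for $Z$ now gives
$$\rho(\sigma_0)^n\le\rho(\Pi c_n^*)\le\big\|\Pi|_{\operatorname{gr}H^4(Z)}\big\|\,\big\|c_n^*|_{\operatorname{gr}H^4(Z)}\big\|\le C'\deg_2f^n.$$
Taking $n$-th roots completes the proof. ∎

**Proof of Theorem A(2).** Fix $N$ and $\alpha,\alpha'\in H^4(X)$. Put
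$$a=\sigma^N\alpha-(\sigma^N\alpha)_X,\qquad b=\sigma^{-N}\alpha'-(\sigma^{-N}\alpha')_X.$$
Expanding, and using that $\sigma$ is an isometry, we find $(Q_{N,n}\alpha,\alpha')=(\sigma^na,b)$.

Both $a$ and $b$ are orthogonal to $H^4(X)$, so they lie in $\mathcal T+\mathcal A$ by Proposition 4.4. Proposition 4.5 then gives $\limsup_n\|Q_{N,n}\|^{1/n}\le\lambda_2(f)$. By Lemma 3.1, $(\mathrm{DDC}_4)$ holds. ∎

## References

- [Ab] S. Abhyankar, *On the valuations centered in a local domain*, Amer. J. Math. 78 (1956).
- [BBS] C. Böhning, H.-C. Graf von Bothmer, P. Sosna, *Some properties of dynamical degrees with a view towards cubic fourfolds*, arXiv:1509.08688.
- [BFJ] S. Boucksom, C. Favre, M. Jonsson, *Degree growth of meromorphic surface maps*, Duke Math. J. 141 (2008).
- [BS] S. Bloch, V. Srinivas, *Remarks on correspondences and algebraic cycles*, Amer. J. Math. 105 (1983).
- [CC] S. Cantat, Y. de Cornulier, *Commensurating actions of birational groups and groups of pseudo-automorphisms*, J. Éc. polytech. Math. 6 (2019).
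- [De] P. Deligne, *La conjecture de Weil I*, Publ. Math. IHÉS 43 (1974).
- [DF] J. Diller, C. Favre, *Dynamics of bimeromorphic maps of surfaces*, Amer. J. Math. 123 (2001).
- [Di] T.-C. Dinh, *Suites d'applications méromorphes multivaluées et courants laminaires*, J. Geom. Anal. 15 (2005).
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [ES] H. Esnault, V. Srinivas, *Algebraic versus topological entropy for surfaces over finite fields*, Osaka J. Math. 50 (2013).
- [FL] M. Fulger, B. Lehmann, *Positive cones of dual cycle classes*, Algebr. Geom. 4 (2017).
- [HT] F. Hu, T. T. Truong, *A dynamical approach to generalized Weil's Riemann hypothesis and semisimplicity*, arXiv:2102.04405.
- [HTX] F. Hu, T. T. Truong, J. Xie, *Tate's question, Standard conjecture D, semisimplicity and Dynamical degree comparison conjecture*, arXiv:2503.09432.
- [Hu] F. Hu, *Cohomological and numerical dynamical degrees on abelian varieties*, arXiv:1901.02618; *Eigenvalues and dynamical degrees of self-maps on abelian varieties*, arXiv:1909.12296.
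- [Ja] U. Jannsen, *Motives, numerical equivalence, and semi-simplicity*, Invent. Math. 107 (1992).
- [Kl] S. Kleiman, *Algebraic cycles and the Weil conjectures*, in *Dix exposés sur la cohomologie des schémas*, North-Holland, 1968.
- [KM] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).
- [Sc] A. J. Scholl, *Classical motives*, Proc. Sympos. Pure Math. 55, Part 1 (1994).
- [Sh] K. V. Shuddhodan, *Algebraic entropy for smooth projective varieties*, arXiv:1903.06522.
- [T1] T. T. Truong, *Relations between dynamical degrees, Weil's Riemann hypothesis and the standard conjectures*, Comment. Math. Helv. 100 (2025). Numbering follows the 2016 preprint, arXiv:1611.01124.
- [T2] T. T. Truong, *Relative dynamical degrees of correspondences over a field of arbitrary characteristic*, J. Reine Angew. Math. 758 (2020); arXiv:1605.05049.
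- [X] J. Xie, *Numerical spectrums control cohomological spectrums*, arXiv:2412.01216; to appear in Duke Math. J.
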